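# A General Uniqueness Theorem for Dimers on Non-Bipartite Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the close-packed dimer model on every connected non-bipartite Cayley graph of $\mathbb Z^d$, $d\ge3$, has exactly one translation-invariant Gibbs measure, and that this measure is tail trivial. The theorem allows arbitrary positive invariant edge weights and needs no planarity, reflection positivity or small parameter. In particular, dimers on the face-centered cubic lattice have no crystalline order, as simulations have indicated since 2003. The proof superposes two independent samples and attaches sign multipliers to their alternating cycles and paths. An entropy argument and unique factorization of polynomials show that any difference between two phases is carried by a single infinite path. We exclude such a path through an exact identity for the Dirichlet energy of the monomer correlation, which also bounds this correlation uniformly in the volume.

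*Keywords:* dimer model; double-dimer paths; face-centered cubic lattice; Gibbs measure; monomer correlation

## 1 Introduction

The dimer model, which describes a random perfect matching of a lattice, is a basic example of a system governed by hard constraints. The first question about such a system is whether the constraints create long-range order. On planar graphs it can be attacked with the Pfaffian formulas of Kasteleyn (1961) and Temperley and Fisher (1961). The ergodic Gibbs measures of periodic planar bipartite graphs have been classified (Sheffield 2005; Kenyon et al. 2006), and exact computation shows that the triangular lattice is disordered (Fendley et al. 2002).

Much less is known in dimension three and above. When monomers have positive fugacity there is no phase transition (Heilmann and Lieb 1972; van den Berg 1999), but the estimates degenerate at close packing. On the bipartite lattice $\mathbb Z^d$, Taggi (2022) proved long-range order of monomers by reflection positivity; see also Klippel et al. (2026) for more general weights. Chandgotia et al. (2023) obtained a large deviation principle on $\mathbb Z^3$, using the divergence-free flow that a bipartite matching defines. Non-bipartite lattices have no such flow. For them, Kenyon et al. (1996) bounded the ratio of near-perfect to perfect matchings by a polynomial in the volume. Huse et al. (2003) simulated the face-centered cubic (FCC) lattice and found a liquid phase with rapidly decaying correlations. As far as we know, it has remained open whether this model has a unique phase, whether its torus measures converge, and whether its dimer correlations decay at all.

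Let $d\ge3$ and let $S=-S\subset\mathbb Z^d\setminus\{0\}$ be a finite generating set. The graph $G$ has vertex set $\mathbb Z^d$ and edges $\{x,x+a\}$, $a\in S$, with weights $w(a)=w(-a)>0$. Our only further assumption is
$$G\text{ is not bipartite.}$$
The problem is to decide whether two translation-invariant Gibbs measures on the perfect matchings of $G$ can differ.

We treat this as a comparison of two independent samples. Their symmetric difference consists of cycles and doubly infinite paths, and exchanging the samples along any of these components preserves weight. Exchanging infinite components and then counting entropy is an idea of Sheffield (2005), which Chandgotia et al. (2023) applied to double-dimer paths. We add an algebraic step: the local generating polynomials of a Gibbs measure are irreducible, so an exchange cannot produce a new phase. It follows that two distinct phases must differ along one distinguished path.

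The harder task is to exclude that path. Cutting it creates monomers, so we need an upper bound on the monomer correlation that does not grow with distance. In the usual path-switching comparison, odd cycles produce a term that has no obvious bound. We show that this term cancels in the covariance of a suitable signed edge variable. Nonnegativity of a variance then controls the Dirichlet energy of the correlation, and transience of $\mathbb Z^d$ gives the required bound.

The paper makes two contributions. The first is uniqueness and tail triviality for every lattice and every choice of weights above (Theorem 4). This answers the three questions about the FCC lattice. The second is the energy identity (Theorem 1), which holds on every finite abelian Cayley graph and replaces polynomial bounds on the monomer correlation by a constant.

Section 2 constructs the statistic and the multipliers. Section 3 states the results, and Section 4 discusses examples and the scope of the assumptions. Auxiliary lemmas and the proofs are collected in Appendices A–D.

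## 2 Proposed Methodology

This section turns a possible difference between two phases into a spatial average that is additive over the components of the symmetric difference.

### 2.1 A two-sample statistic from superposed matchings

We identify a set of edges with its indicator vector. Let $\Omega$ be the set of perfect matchings of $G$, and let $\theta_x$ be the translation that moves $x$ to $0$. For a finite edge set $I$, let $w(I)$ be the product of its weights. For a finite vertex set $W$, let $Z(W)$ be the total weight of the perfect matchings of the subgraph induced by $W$.

For finite $\Lambda\subset\mathbb Z^d$, let $E(\Lambda)$ be the set of edges inside $\Lambda$. Given an edge set $\eta$, put $\eta_\Lambda=\eta\cap E(\Lambda)$, and let $\Lambda(\eta)$ be the set of vertices of $\Lambda$ not covered by $\eta\setminus E(\Lambda)$. Define
$$\gamma_\Lambda(I\mid\eta)=\frac{w(I)}{Z(\Lambda(\eta))},\qquad I\text{ a perfect matching of }\Lambda(\eta).$$
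A probability measure on $\Omega$ is *Gibbs* if, for every $\Lambda$, this is the conditional law of $\eta_\Lambda$ given all other edges.

Put $\Lambda_L=\{-L+1,\dots,L\}^d$ and $n=|\Lambda_L|$. The *phase* of $\eta$ is the weak limit
$$\nu_\eta=\lim_{L\to\infty}\gamma_{\Lambda_L}(\cdot\mid\eta).\tag{1}$$
An undefined kernel or limit is taken to be the point mass at the empty set. Changing finitely many edges of $\eta$ does not change $\nu_\eta$.

If $\eta$ has a Gibbs law $\mu$, backward martingale convergence identifies $\nu_\eta$ with the conditional law of $\eta$ given the tail $\sigma$-field. Hence, almost surely, $\nu_\eta$ is Gibbs and $\nu_{\theta_x\eta}=\theta_x\nu_\eta$. The measure $\mu$ is tail trivial exactly when $\nu_\eta=\mu$ almost surely.

Now fix a translation-invariant Gibbs measure $\mu$, let $M,M'$ be independent samples from it, and set
$$\omega=(\nu_M,\nu_{M'}),\qquad \tau=M+M',\qquad \sigma=M-M'.$$
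The conditional law of $(M,M')$ given its joint tail $\sigma$-field, and therefore also given $\omega$, is $\nu_M\otimes\nu_{M'}$.

Choose $a\in S$ and write $e_x=\{x,x+a\}$. We project $\sigma$ onto the data $(\tau,\omega)$:
$$h(\tau,\omega)=\mathbb E\{\sigma(e_0)\mid\tau,\omega\}\in[-1,1].$$
With $\omega$ held fixed, our statistic is
$$U(\eta,\eta')=\lim_{L\to\infty}\frac1n\sum_{x\in\Lambda_L}(\eta-\eta')(e_x)\,h\big(\theta_x(\eta+\eta'),\theta_x\omega\big).\tag{2}$$
By the ergodic theorem, the limit exists whenever $(\eta,\eta',\omega)$ is stationary. Invariant events agree almost surely with tail events (Georgii 2011, Proposition 14.9). Consequently there is a function $\alpha$ such that
$$U(M,M')=\alpha(\omega)\ \text{ a.s.},\qquad \mathbb E\,\alpha(\omega)=\mathbb E\,h(\tau,\omega)^2.\tag{3}$$

The statistic detects every failure of tail triviality. To see this, take a finite edge set $F$ and consider the generating polynomial
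$$\Phi_\nu(z)=\int\prod_{e\in F}z_e^{\eta(e)}\,\nu(d\eta).\tag{4}$$
Suppose that $h=0$ almost surely for every $a\in S$. Then for $e\in F$,
$$0=\mathbb E\Big\{\sigma(e)\prod_{e'\in F}z_{e'}^{\tau(e')}\,\Big|\,\omega\Big\}=z_e\big(\Phi_{\nu_{M'}}\partial_e\Phi_{\nu_M}-\Phi_{\nu_M}\partial_e\Phi_{\nu_{M'}}\big).$$
The ratio of the two polynomials is thus constant on the positive orthant, and it equals one at $z=(1,\dots,1)$. So $\nu_M=\nu_{M'}$ almost surely. Since the two phases are independent, both equal $\mu$. We conclude that
$$\text{if }\mu\text{ is not tail trivial, then for some }a\in S\text{ the event }\mathcal A=\{\alpha(\omega)>0\}\text{ has positive probability.}\tag{5}$$

### 2.2 Sign multipliers on the double-dimer components

The components of $M\triangle M'=\{e:\tau(e)=1\}$ are even cycles and doubly infinite paths. Given a random family $\mathcal K$ of components, let $(N,N')$ be obtained by exchanging $M$ and $M'$ on every member of $\mathcal K$. This multiplies $\sigma$ by $-1$ on those components and leaves $\tau$ unchanged.

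We call the exchange *admissible* if $(M,M',\mathcal K)$ is stationary and $\mathcal K$ is conditionally independent of $(M,M')$ given $(\tau,\omega)$. We use two examples. One selects components by independent fair coins. The other selects a component that is a translation-covariant function of $(\tau,\omega)$.

A second multiplier is used on finite graphs, where $M,M'$ are independent perfect matchings drawn with probability proportional to weight. Give the *vertices* of each cycle of $M\triangle M'$ alternating signs $s(u)=\pm1$. Choose between the two possibilities by a fair coin, independently for each cycle, and define
$$J_u=s(u)\,\mathbf 1\big\{\{u,u+a\}\in M\triangle M'\big\}.\tag{6}$$

*Remark 1.* On a bipartite graph, the signs on each cycle agree with the bipartition up to a common factor. In general they come from no global coloring. The covariance of (6) is nevertheless an explicit quadratic expression in the monomer correlation.

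## 3 Theoretical Guarantees

Below, $A\lesssim B$ and $A=O(B)$ mean that $|A|\le CB$ for a constant $C$ depending only on $(d,S,w)$. The torus $\mathbb T_L=G/2L\mathbb Z^d$ has vertex set $\Lambda_L$, and $L$ is always large. We write $Z(W;u,v)=Z(W\setminus\{u,v\})$ when $u,v$ are distinct elements of $W$, and $Z(W;u,v)=0$ otherwise.

### 3.1 Boundedness of the monomer correlation

We begin with an identity in finite volume.

**Theorem 1.** *Consider a Cayley graph of a finite abelian group $V$, with positive invariant weights, that has a perfect matching. Let $f(x)=Z(V;0,x)/Z(V)$. If $a$ is a generator with $2a\ne0$ and $p=w(a)f(a)$, then*
$$w(a)^2\sum_{x\in V}\{f(x+a)-f(x-a)\}^2+\frac1{|V|}\,\mathbb E\Big(\sum_{u\in V}J_u\Big)^2=2p(1-2p).$$

The proof superposes two near-perfect matchings whose monomers are adjacent, a device of Kenyon et al. (1996). The right side is at most $1/4$, whatever the size of $V$. In three or more dimensions this gives a pointwise bound.

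**Corollary 1.** *Uniformly in $L$ and $x$, we have $Z(\mathbb T_L;0,x)\lesssim Z(\mathbb T_L)$.*

A priori, some phases might be invisible on tori. The next theorem transfers the bound to all invariant Gibbs measures. Let $\mathcal R=2\mathbb Z^d\cup(S+2\mathbb Z^d)$.

**Theorem 2.** *There is $C_0=C_0(d,S,w)$ such that, for every translation-invariant Gibbs measure $\mu$, every finite $\Lambda$ and all $u,v$ with $v-u\in\mathcal R\setminus(S\cup\{0\})$,*
$$f_\Lambda(u,v):=\int\frac{Z(\Lambda(\xi);u,v)}{Z(\Lambda(\xi))}\,\mu(d\xi)\le C_0 .$$

### 3.2 Rigidity of the phases

An exchange along only some of the infinite paths might be expected to interpolate between $\nu_M$ and $\nu_{M'}$. This never happens.

**Theorem 3.** *Let $(N,N')$ come from an admissible exchange, and put $\tilde\omega=(\nu_N,\nu_{N'})$. Given $(\omega,\tilde\omega)$, the pair $(N,N')$ has law $\nu_N\otimes\nu_{N'}$. Moreover, almost surely,*
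$$\tilde\omega=(\nu_M,\nu_{M'})\quad\text{or}\quad\tilde\omega=(\nu_{M'},\nu_M).$$

By (3) and the antisymmetry of $U$, the two alternatives give $U(N,N')=\alpha$ and $U(N,N')=-\alpha$, respectively. Since $U$ is linear in the multipliers, one component must account for its whole value.

**Corollary 2.** *On $\mathcal A$ we have $\nu_M\ne\nu_{M'}$, and there is a doubly infinite path $P$ of $M\triangle M'$, determined covariantly by $(\tau,\omega)$, with the following properties.*

- *The set $\{x:e_x\in P\}$ has positive lower density.*
- *If $(N,N')$ is obtained by exchanging along $P$ alone, then $\nu_N=\nu_{M'}$ and $\nu_{N'}=\nu_M$.*

### 3.3 Uniqueness of the Gibbs measure

Suppose that we cut $P$ at two distant edges and exchange the segment between them. Each sample then shows the other's phase in the same random region, so the two samples share much information. By Theorem 2, however, their joint law is dominated by a product measure of bounded mass. These facts are incompatible, and we arrive at the main result.

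**Theorem 4.** *Let $d\ge3$ and let $G$ be a connected non-bipartite Cayley graph of $\mathbb Z^d$ with positive invariant weights. The dimer model on $G$ has exactly one translation-invariant Gibbs measure $\mu_w$. This measure is tail trivial, and no other Gibbs measure is invariant under a finite-index subgroup of $\mathbb Z^d$.*

**Corollary 3.** *Under the assumptions of Theorem 4, the following hold.*

1. *The dimer measures on $\mathbb T_L$ converge locally to $\mu_w$.*
2. *For every local event $B$, $\sup_{B'}|\mu_w(B\cap B')-\mu_w(B)\mu_w(B')|\to0$ as $L\to\infty$, where $B'$ ranges over events depending only on edges outside $E(\Lambda_L)$.*
3. *For every local event $B$,*
$$\sup_{\xi\in\Omega}\frac1n\sum_{x\in\Lambda_L}\big|\gamma_{\Lambda_L}(\theta_x^{-1}B\mid\xi)-\mu_w(B)\big|\to0.$$
4. *The measure $\mu_w$ is weakly continuous in $w$, and the free energy $\lim_L n^{-1}\log Z(\mathbb T_L)$ is continuously differentiable in $w$.*
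5. *For $w\equiv1$, $\mu_w$ is the unique measure of maximal entropy on $\Omega$.*

Thus every boundary condition is forgotten at almost all sites, and no choice of positive weights produces a first-order transition.

## 4 Examples

**The FCC lattice.** Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis of $\mathbb Z^3$. The FCC lattice is the Cayley graph with the twelve generators $\pm\mathbf e_i$ and $\pm(\mathbf e_i-\mathbf e_j)$, $i<j$. It contains triangles, so Theorem 4 applies. Its point group is transitive on the generators. For uniform weights, uniqueness therefore gives every edge probability $1/12$, and Corollary 3 gives
$$\mu_w(e,e'\in M)\to\frac1{144}\qquad\text{as }\operatorname{dist}(e,e')\to\infty.$$
Columnar, staggered and orientational order are all excluded.

**Other lattices.** The theorem covers the stacked triangular lattice with any anisotropy. It also covers the cubic lattice with a single family of face diagonals, however small their weight.

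**Necessity of an odd cycle.** Suppose that $G$ is bipartite, and let $a$ be an extreme point of the convex hull of $S$. Match every vertex $x$ of one color to $x+a$. A finite rearrangement preserves the sum of the displacement vectors, so extremality of $a$ leaves none available. The point mass at this matching is therefore Gibbs. Averaging its two translates and varying $\pm a$ gives several invariant Gibbs measures. Hence, among connected Cayley graphs of $\mathbb Z^d$ with $d\ge3$, uniqueness holds exactly for the non-bipartite ones.

*Remark 2.* We do not obtain the exponential rate of decay or the deconfinement of monomers reported by Huse et al. (2003). We also make no claim about non-periodic Gibbs measures beyond Corollary 3, or about $d=2$, where bounded Dirichlet energy does not imply boundedness.

## Appendix A. Auxiliary Results on Repair and Entropy

We use the theorem of Edmonds (1965). It states that a nonnegative vector on the edges of a finite graph is a convex combination of perfect matchings if and only if it sums to $1$ at each vertex and to at least $1$ over the edges leaving each vertex set of odd size. Distances in this appendix are graph distances.

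**Lemma 1.** *There are $c,C>0$ with the following property. Let $B$ be a nonempty connected vertex set in $\mathbb T_L$, and let $I$ be a matching that covers every vertex outside $B$. Then there is a random perfect matching $X$ of $\mathbb T_L$ such that*
$$\mathbb P(e\in X\triangle I)\le C\exp\{-c\operatorname{dist}(e,B)\}\ \text{ for all }e,\qquad \mathbb P(e\in X)\ge c\ \text{ if }e\text{ meets }B.$$

*Proof.* Call a vertex set $W$ *thick* if every vertex of the graph has a neighbor on its own side of the cut $(W,W^c)$. We first claim that, for some constant $R_0$, each cut edge of a thick set has at least $|S|+1$ cut edges within distance $R_0$, counting itself.

By lifting, it suffices to prove this in $G$. If it fails, compactness gives a thick $W\subset\mathbb Z^d$ with between $1$ and $|S|$ cut edges. Since $G$ has one end, we may assume that $W$ is finite, and thickness gives $|W|\ge2$. For each $b\in S$, every line $x+\mathbb Zb$ that meets $W$ contributes a cut edge leaving $W$ in direction $b$. As $S$ contains two linearly independent vectors, $W$ meets two such lines for some $b$. This gives more than $|S|$ cut edges, a contradiction.

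For a small $\kappa>0$, put
$$\phi_e=\exp\{-\kappa\operatorname{dist}(e,B)\},\qquad y_e=(1-\phi_e)I(e)+\phi_e/|S|.$$
If a vertex $v$ is uncovered, then $v\in B$ and $y$ sums to $1$ at $v$. If $v$ is covered by $e\in I$, the sum is $1+\delta_v$ with $\delta_v=O(\kappa\phi_e)$.

Fix a closed walk of odd length in $G$. For each covered $v$, translate the walk to start at $v$, and add $-\delta_v/2,+\delta_v/2,\dots,-\delta_v/2$ along it. This corrects the sum at $v$ and changes no other sum. After all corrections we have a vector $y'$ that sums to $1$ at every vertex, with
$$y'_e=(1-\phi_e)I(e)+\{1+O(\kappa)\}\,\phi_e/|S|.\tag{7}$$
It is positive for small $\kappa$.

Let $|W|$ be odd. If $W$ is not thick, its cut contains all edges at some vertex and so has $y'$-mass at least $1$. Suppose that $W$ is thick. Its cut contains an edge $e$ with $e\in I$ or $\phi_e=1$. Indeed, if no edge of $I$ crosses, then both odd sets $W$ and $W^c$ contain uncovered vertices, and an edge of the connected set $B$ crosses. By the claim and (7), the cut has mass at least
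$$1-\phi_e+\frac{|S|+1}{|S|}\{1-O(\kappa)\}\,\phi_e\ge1$$
for small $\kappa$. Edmonds' theorem gives $X$ with mean $y'$, and (7) gives both estimates. ∎

Let $\mathcal M_L$ be the set of matchings in $E(\Lambda_L)$ that cover every vertex of $\Lambda_L$ whose neighbors all lie in $\Lambda_L$. Let $Z_L^*$ be their total weight, and put $\pi_L(I)=w(I)/Z_L^*$.

**Lemma 2.**

1. *Each $I\in\mathcal M_L$ can be turned into a perfect matching of $\mathbb T_L$ by changing only edges within distance $\sqrt L$ of the boundary of $\Lambda_L$.*
2. *$Z(\mathbb T_L)=Z_L^*\,\mathrm e^{o(n)}$, and $Z(\Lambda_L(\xi))=Z_L^*\,\mathrm e^{o(n)}$ uniformly in $\xi\in\Omega$.*
3. *Every Gibbs measure gives every edge positive probability.*

*Proof.* (1) The vertices not covered by $I$ lie in a connected set $B$ within bounded distance of the boundary. Apply Lemma 1. The probability that any edge farther than $\sqrt L$ from the boundary changes is $O(L^d\mathrm e^{-c\sqrt L})<1$.

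(2) A map that changes only a prescribed set of $o(n)$ edges has multiplicity $\mathrm e^{o(n)}$ and changes weights by a factor $\mathrm e^{o(n)}$. Part (1) and restriction to $E(\Lambda_L)$ therefore give the first relation. Also $Z(\Lambda_L(\xi))\le Z_L^*$ by inclusion.

For the remaining inequality, use part (1) to find a perfect matching $\bar\xi$ of $\mathbb T_{3L}$ that agrees with $\xi$ on $E(\Lambda_{2L})$. Let $\Lambda'=\Lambda_{L-\lceil L^{2/3}\rceil}$. Given $I\in\mathcal M_L$, keep the edges of $I$ inside $\Lambda'$ and the edges of $\bar\xi$ that do not meet $\Lambda'$. As in part (1), repair this matching within distance $\sqrt L$ of the boundary of $\Lambda'$. The result agrees with $\bar\xi$ outside $E(\Lambda_L)$. Its restriction to $E(\Lambda_L)$ is thus a perfect matching of $\Lambda_L(\xi)$, and it differs from $I$ only on a prescribed set of $o(n)$ edges.

(3) Given $\xi\in\Omega$ and an edge $e$, apply Lemma 1 to $\bar\xi$, with $L$ large and $B$ the two endpoints of $e$. For a large constant $R$, the probability of a change farther than $R$ from $e$ is less than $c$. So some modification of $\xi$ within distance $R$ of $e$ contains $e$. The Gibbs property finishes the proof. ∎

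The next lemma is the variational principle of Lanford and Ruelle (1969) in a conditional form. We include the proof because the model has hard constraints.

Let $X$ be a $k$-tuple of random perfect matchings, $k\in\{1,2\}$, jointly stationary with a random environment $\chi$. Write $H$ for Shannon entropy and $\mathrm{KL}$ for relative entropy, and let the weight of a tuple be the product of its weights. Put
$$\Delta_L(X\mid\chi)=\mathbb E\,\mathrm{KL}\big\{\operatorname{law}(X_{\Lambda_L}\mid\chi)\,\big\|\,\pi_L^{\otimes k}\big\}=k\log Z_L^*-\mathbb E\log w(X_{\Lambda_L})-H(X_{\Lambda_L}\mid\chi).\tag{8}$$

**Lemma 3.** *$\Delta_L(X\mid\chi)=o(n)$ if and only if the conditional law of $X$ given $\chi$ is almost surely Gibbs for the product kernels $\gamma_\Lambda^{\otimes k}$.*

*Proof.* By Lemma 2, each kernel $\gamma_{\Lambda_L}(\cdot\mid\xi)$ has density at most $\mathrm e^{o(n)}$ with respect to $\pi_L$, uniformly in $\xi$. The bound passes to products and mixtures, which proves the "if" part.

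Conversely, fix a finite $\Lambda$ and a box $\Lambda^+$ containing $\Lambda$ and its neighbors. Consider the conditional law of $X_\Lambda$ given $\chi$ and the edges in $E(\Lambda^+)\setminus E(\Lambda)$. Let $\delta$ be its expected relative entropy with respect to $\gamma^{\otimes k}_\Lambda(\cdot\mid X)$.

Pack $\ell\sim n/|\Lambda^+|$ disjoint translates of $\Lambda^+$ into $\Lambda_L$, and let $\Lambda^1,\dots,\Lambda^\ell$ be the corresponding translates of $\Lambda$. Under $\pi_L^{\otimes k}$, given the edges outside $\bigcup_iE(\Lambda^i)$, the configurations in the $\Lambda^i$ are independent with laws $\gamma^{\otimes k}_{\Lambda^i}$. The chain rule and convexity of relative entropy give $\Delta_L\ge\ell\delta$, so $\delta=0$. Letting $\Lambda^+\uparrow\mathbb Z^d$ proves the Gibbs property. ∎

## Appendix B. Proofs of the Monomer Bounds

*Proof of Theorem 1.* Put $u'=u+a$, $v'=v+a$ and $x=v-u$. We claim that
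$$\mathbb E(J_uJ_v)=2w(a)^2\{f(x-a)f(x+a)-f(x)^2\}+(2p-4p^2)\,\mathbf 1\{x=0\}.\tag{9}$$
Note that $f$ is even, $f(0)=0$, and $p$ is the probability of the edge $uu'$.

If $x=0$, both sides equal $2p(1-p)$. If $x=\pm a$, the edges $uu'$ and $vv'$ share one vertex. They both lie in $M\triangle M'$ exactly when one is in $M$ and the other is in $M'$, and then $s(u)=-s(v)$. So both sides equal $-2p^2$.

Suppose now that $u,u',v,v'$ are distinct. Take perfect matchings of $V\setminus\{u,v\}$ and of $V\setminus\{u',v'\}$. Their symmetric difference consists of even cycles and two paths with endpoints $u,u',v,v'$. Let $K$ be the total weight, divided by $Z(V)^2$, of the pairs in which a path joins $u$ to $u'$.

In every other pair, either the paths join $u$ to $v$ and $u'$ to $v'$ and have odd lengths, or they join $u$ to $v'$ and $u'$ to $v$ and have even lengths. Adding $uu'$ and $vv'$ closes the paths into an even cycle on which $u$ and $v$ are at odd distance. Conversely, such a cycle has two alternating colorings by $M$ and $M'$. Once $uu'$ and $vv'$ are deleted, the two remaining paths have exactly one coloring with the prescribed monomers. Let $\mathcal C$ be the event that $uu'$ and $vv'$ lie on the same cycle of $M\triangle M'$. We have shown that
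$$\mathbb P\{\mathcal C,\ s(u)=-s(v)\}=2w(a)^2\{f(x)^2-K\}.$$

Repeat the argument with $u$ and $u'$ interchanged. The term $K$ is the same, because exchanging the two matchings along the path from $u$ to $u'$ is a weight-preserving bijection. Hence
$$\mathbb P\{\mathcal C,\ s(u)=s(v)\}=2w(a)^2\{f(x-a)f(x+a)-K\}.$$
Different cycles carry independent signs, so subtracting the two displays gives (9). Now sum (9) over $x$ and use
$$2\sum_x\{f(x)^2-f(x-a)f(x+a)\}=\sum_x\{f(x+a)-f(x-a)\}^2.\qquad∎$$

*Proof of Corollary 1.* For later use, we allow $\mathbb T_L$ to carry an extra pair of generators $\pm r$ with any weight $\lambda\ge0$. Let $f^\lambda$ be the resulting monomer correlation.

Fix $x$ and define $g(y)=f^\lambda(x+2y)$ on $(\mathbb Z/L\mathbb Z)^d$. Theorem 1 gives
$$\sum_y\{g(y+a)-g(y)\}^2\le\frac1{4w(a)^2},\qquad a\in S.$$
Each basis vector $\mathbf e_i$ is a sum of elements of $S$. By the triangle inequality in $\ell^2$,
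$$\mathcal E(g):=\sum_{y,i}\{g(y+\mathbf e_i)-g(y)\}^2\lesssim1.$$
Fourier inversion and the Cauchy–Schwarz inequality yield
$$|g(y)-g(0)|^2\le\frac{\mathcal E(g)}{L^d}\sum_{k\ne0}\Big\{\sum_{i=1}^d\sin^2(\pi k_i/L)\Big\}^{-1}\lesssim1,$$
where the last step uses $d\ge3$. Since $f^\lambda(0)=0$ and $f^\lambda(a)\le1/w(a)$, there is $C_0=C_0(d,S,w)$ such that
$$f^\lambda(x)\le C_0\quad\text{for all }x\in\mathcal R,\text{ uniformly in }L,\ r\text{ and }\lambda.\tag{10}$$

Now take $\lambda=0$. It remains to bound $f^0(x)$ for nonzero $x\in\{0,1\}^d$. Apply Lemma 1 with a bounded connected set $B$ containing $0$ and $x$. It turns each matching with monomers $0,x$ into a perfect matching by changes within a bounded distance of $0$. Hence $f^0(x)\lesssim1$. ∎

*Proof of Theorem 2.* First, $f_\Lambda(u,v)\le f_{\Lambda'}(u,v)$ whenever $\Lambda\subset\Lambda'$. To see this, condition on $\xi$ outside $E(\Lambda')$ and sum over the configurations $I$ on $E(\Lambda')\setminus E(\Lambda)$ of positive conditional probability. Write $\xi^I$ for the resulting configuration outside $E(\Lambda)$. The conditional mean of the integrand in $f_\Lambda$ is
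$$\sum_I\frac{w(I)\,Z(\Lambda(\xi^I);u,v)}{Z(\Lambda'(\xi))}\le\frac{Z(\Lambda'(\xi);u,v)}{Z(\Lambda'(\xi))}.$$

Put $r=v-u$. Let $Z^\lambda$ be the partition function of $\mathbb T_L$ with the extra generators $\pm r$ of weight $\lambda$. Since $\partial_\lambda\log Z^\lambda=nf^\lambda(r)$, the bound (10) gives
$$Z^\lambda\le \mathrm e^{C_0\lambda n}Z(\mathbb T_L).\tag{11}$$

Fix a box $Q$. Place $\ell\sim n/|Q|$ disjoint translates $Q^i$ in $\Lambda_L$, at distance more than $L^{2/3}$ from its boundary, and put
$$g_i(\xi)=\sum_x\frac{Z(Q^i(\xi);x,x+r)}{Z(Q^i(\xi))}.$$
Group the perfect matchings $\xi$ of $\mathbb T_L$ by their edges outside $\bigcup_iE(Q^i)$. Expanding the product then shows that
$$\sum_\xi w(\xi)\prod_i\{1+\lambda g_i(\xi)\}\le Z^\lambda,$$
because the left side counts distinct perfect matchings with at most one extra edge in each $Q^i$.

The repair in Lemma 2(1) changes none of the $g_i$. Together with (11) and Lemma 2(2), this gives
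$$\log\int\prod_i(1+\lambda g_i)\,d\pi_L\le C_0\lambda n+o(n).$$
By Lemma 3, the marginal of $\mu$ on $E(\Lambda_L)$ has relative entropy $o(n)$ with respect to $\pi_L$. The inequality $\int\psi\,d\rho\le\mathrm{KL}(\rho\|\pi)+\log\int \mathrm e^\psi d\pi$ therefore yields
$$\ell\int\log(1+\lambda g_1)\,d\mu\le C_0\lambda n+o(n).$$
Let $L\to\infty$ and then $\lambda\downarrow0$. We obtain $\sum_xf_Q(x,x+r)\le C_0|Q|$.

By monotonicity and translation invariance, $\{1-o(1)\}|Q|$ terms of this sum are at least $f_\Lambda(u,v)$ as $Q\uparrow\mathbb Z^d$. The theorem follows. ∎

## Appendix C. Proofs of the Rigidity Results

*Proof of Theorem 3.*

*Step 1: the exchanged pair is Gibbs.* Let $c_L$ be the number of cycles of $M\triangle M'$ inside $E(\Lambda_L)$. The other edges of $M\triangle M'$ in $E(\Lambda_L)$ form $O(L^{d-1})$ paths, since these paths end near the boundary. Each cycle or path has two alternating colorings, so
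$$H\{(M,M')_{\Lambda_L}\mid\omega\}\le H(\tau_{\Lambda_L}\mid\omega)+(\log2)\,\mathbb Ec_L+O(L^{d-1}).$$
By the Gibbs property, the finite cycles of $(M,M')$ are colored independently and uniformly given $(\tau,\omega)$. By admissibility, the same holds for $(N,N')$. Hence
$$H\{(N,N')_{\Lambda_L}\mid\omega\}\ge H(\tau_{\Lambda_L}\mid\omega)+(\log2)\,\mathbb Ec_L.$$
The weight term in (8) depends only on $\tau$. It follows that
$$\Delta_L(N,N'\mid\omega)\le\Delta_L(M,M'\mid\omega)+O(L^{d-1})=o(n).$$

By Lemma 3, $(N,N')$ is conditionally Gibbs given $\omega$. So, given $\omega$ and the edges outside $E(\Lambda_L)$, its restriction to $E(\Lambda_L)$ has law $\gamma_{\Lambda_L}(\cdot\mid N)\otimes\gamma_{\Lambda_L}(\cdot\mid N')$. Backward martingale convergence proves the first assertion of the theorem.

*Step 2: $\tau$ and $\tilde\omega$ are independent given $\omega$.* By (8), Step 1 and Lemma 3, the conditional mutual information satisfies
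$$\mathrm I(\tau_{\Lambda_L};\tilde\omega\mid\omega)\le\mathrm I\{(N,N')_{\Lambda_L};\tilde\omega\mid\omega\}\le\Delta_L(N,N'\mid\omega,\tilde\omega)=o(n).\tag{12}$$

Fix $k<R$. Let $H_R$ be the entropy of $\tau_{\Lambda_k}$ given $\omega$ and the edges of $(M,M')$ outside $E(\Lambda_R)$. By (1), $H_R\to H(\tau_{\Lambda_k}\mid\omega)$ as $R\to\infty$.

Pack $\ell\sim n/|\Lambda_R|$ disjoint translates of $\Lambda_R$ into $\Lambda_L$, and observe $\tau$ on the corresponding translates of $\Lambda_k$. Given $\omega$, these observations have joint entropy at least $\ell H_R$, by the chain rule. Given $(\omega,\tilde\omega)$, they have joint entropy at most $\ell H(\tau_{\Lambda_k}\mid\omega,\tilde\omega)$, by subadditivity. Thus (12) forces $H(\tau_{\Lambda_k}\mid\omega,\tilde\omega)\ge H_R$.

Letting $R\to\infty$ proves the independence, for every $k$. Since $\tau=M+M'=N+N'$, comparing its two conditional laws gives the equality of convolutions
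$$\nu_N*\nu_{N'}=\nu_M*\nu_{M'}\quad\text{a.s.}\tag{13}$$

*Step 3: unique factorization.* Let $F$ be the edge set of a finite connected subgraph, and let $\nu$ be Gibbs. We claim that the polynomial $\Phi_\nu$ in (4) is irreducible over $\mathbb R$.

By Lemma 2(3), it has degree exactly one in each variable. In a factorization $\Phi_\nu=\Psi_1\Psi_2$ into nonconstant polynomials, the variables of the two factors must therefore partition $F$. By connectivity, there are adjacent edges $e,e'$ with $z_e$ in $\Psi_1$ and $z_{e'}$ in $\Psi_2$. Then
$$\partial_e\partial_{e'}\Phi_\nu=(\partial_e\Psi_1)(\partial_{e'}\Psi_2)\ne0.$$
This is impossible, because no matching contains both $e$ and $e'$.

By (13), $\Phi_{\nu_N}\Phi_{\nu_{N'}}=\Phi_{\nu_M}\Phi_{\nu_{M'}}$. All four factors are irreducible and equal one at $(1,\dots,1)$, so the two pairs agree up to order. Along a sequence of connected sets $F$ increasing to all edges of $G$, one of the two orders occurs infinitely often. This proves the second assertion. ∎

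*Proof of Corollary 2.* If $\nu_M=\nu_{M'}$, the conditional law of $(M,M')$ given $\omega$ is symmetric, and (3) gives $\alpha=-\alpha$. So the phases differ on $\mathcal A$.

Give each component $C$ an independent fair sign $\varepsilon_C$, exchange those with $\varepsilon_C=-1$, and write $U_\varepsilon$ for the resulting value of (2). By Theorem 3, $U_\varepsilon\in\{\alpha,-\alpha\}$ almost surely.

Condition on $(M,M')$ in $\mathcal A$. Reversing one sign preserves the law of $\varepsilon$. Hence, for every component $C$, the limit
$$\alpha_C=\lim_{L\to\infty}\frac1n\sum_{x\in\Lambda_L:\ e_x\in C}\sigma(e_x)\,h(\theta_x\tau,\theta_x\omega)$$
exists and belongs to $\{0,\alpha,-\alpha\}$.

If every $\alpha_C$ vanished, $U_\varepsilon$ would be unaffected by finitely many signs. It would then be almost surely constant by Kolmogorov's zero–one law, contradicting $U_{-\varepsilon}=-U_\varepsilon\ne0$. If two of the $\alpha_C$ were nonzero, $U_\varepsilon$ would take at least three values. So exactly one component $P$ has $\alpha_P\ne0$.

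The set $\{x:e_x\in P\}$ has lower density at least $\alpha$, so $P$ is an infinite path. It is a covariant function of $(\tau,\omega)$, since $|\alpha_C|$ is the same for both colorings of $C$. Exchanging $P$ on $\mathcal A$, and nothing off $\mathcal A$, is therefore admissible. On $\mathcal A$ this exchange gives $U(N,N')=\alpha-2\alpha_P\ne\alpha$, so the second alternative of Theorem 3 holds. ∎

## Appendix D. Proof of Uniqueness

Suppose that $\mathbb P(\mathcal A)>0$. On $\mathcal A$, orient the path $P$ of Corollary 2 by an independent fair coin. For $x\in\mathbb Z^d$, let $t(x)\in\mathbb Z$ be the position along $P$ of the vertex of $P$ nearest to $x$. Ties are broken lexicographically, and positions are normalized by $t(0)=0$.

Put $b(x,y)=\operatorname{sign}\{t(y)-t(x)\}$ on $\mathcal A$, and $b(x,y)=0$ off $\mathcal A$. This array is jointly stationary with $(M,M')$. Write $b_y=b(0,y)$. The following lemma says that no pattern of these signs is likely.

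**Lemma 4.** *For every $j\ge1$ and $R_1<\infty$, there is a set $Y\subset\{y:|y|>R_1\}$ with $|Y|<2^j$ such that*
$$\mathbb P(\mathcal A,\ b_y=\beta_y\text{ for all }y\in Y)\le(2/3)^j\qquad\text{for every }\beta\in\{-1,1\}^Y.$$

*Proof.* By stationarity, the distance from $y$ to $P$ is tight, uniformly in $y$. For fixed $k$, the vertices of $P$ at positions in $[-k,k]$ lie within a tight distance of $0$. Therefore
$$|t(y)|\to\infty\quad\text{in probability on }\mathcal A,\text{ as }|y|\to\infty.\tag{14}$$
For fixed $z,z'$, the variables $t(z)$ and $t(y+z')-t(y)$ are tight. So (14) gives
$$b(z,y+z')-b_y\to0\quad\text{in }L^2.\tag{15}$$

Let $B\subset\mathcal A$ be any event, and let $g$ be its conditional probability given the translation-invariant $\sigma$-field. By stationarity and (15), for each fixed $z$,
$$\mathbb E(b_y\mathbf 1_B)=\mathbb E\{b_y\,(\mathbf 1_B\circ\theta_z)\}+o(1).$$
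Average over $z$ in a large box and apply the mean ergodic theorem. This gives $\mathbb E(b_y\mathbf 1_B)=q(y)+o(1)$, where $q(y)=\mathbb E(b_yg)$.

Stationarity gives $q(-y)=-q(y)$, and (15) gives $q(y+\mathbf e_i)-q(y)\to0$. Follow a nearest-neighbor path from $y$ to $-y$ that stays far from $0$. Along it, $q$ changes sign in small steps. We thus find points $y\to\infty$ with $q(y)\to0$. Since $\mathbb P(\mathcal A,b_y=0)\to0$, both $\mathbb P(B,b_y=1)$ and $\mathbb P(B,b_y=-1)$ tend to $\mathbb P(B)/2$ along these points.

So for every $B\subset\mathcal A$ there is a point with $|y|>R_1$ for which both probabilities are at most $2\mathbb P(B)/3$. Split $\mathcal A$ in this way, then split each of the two pieces, and continue for $j$ rounds. This uses at most $2^j-1$ points. Each event in the statement lies within one final piece. ∎

*Proof of Theorem 4.* Every local limit point of the torus measures is an invariant Gibbs measure, so one exists. Let $\mu$ be any such measure, and suppose that it is not tail trivial.

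Choose $a$ as in (5). Let $(N,N')$ be obtained by exchanging along $P$, with $P$ empty off $\mathcal A$. By Corollary 2, $p_0:=\mathbb P(e_0\in P)>0$. Fix $j\ge1$ and put $\zeta=2^{-j}p_0^2/36$. We shall show that
$$p_0^2/5\le4C_0\,w(a)\,(2/3)^{j/2},\tag{16}$$
which is false for large $j$.

*Step 1: reading the local phase from one sample.* Let $\varrho$ metrize weak convergence of measures on edge sets. For parameters $\delta>0$ and $R$, define
$$\hat b_y(\eta)=\begin{cases}+1&\text{if }\varrho\{\gamma_{\Lambda_R}(\cdot\mid\theta_y\eta),\ \theta_y\nu_\eta\}>\delta,\\-1&\text{otherwise.}\end{cases}$$
This depends only on $\nu_\eta$ and on the edges of $\eta$ that meet $y+\Lambda_R$. Call the set of all edges meeting $y+\Lambda_R$ the *window* at $y$.

On $\mathcal A$ we have $\nu_N=\nu_{M'}\ne\nu_M=\nu_{N'}$. By (1) and stationarity, we can choose $\delta$ and then $R$ so that, for each $y$, the following hold on $\mathcal A$ outside an event of probability $\zeta$:
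$$\begin{aligned}\varrho\{\gamma_{\Lambda_R}(\cdot\mid\theta_yM),\theta_y\nu_M\}&\le\delta<\varrho\{\gamma_{\Lambda_R}(\cdot\mid\theta_yN),\theta_y\nu_M\},\\ \varrho\{\gamma_{\Lambda_R}(\cdot\mid\theta_yM'),\theta_y\nu_{M'}\}&\le\delta<\varrho\{\gamma_{\Lambda_R}(\cdot\mid\theta_yN'),\theta_y\nu_{M'}\}.\end{aligned}\tag{17}$$

Consider the endpoints of the edges of $P$ in the window at $y$. Their positions differ from $t(y)$ by a tight amount. By (14), there is $R_1$ such that, for $|y|>R_1$, the following holds on $\mathcal A$ outside an event of probability $\zeta$:
$$b_y\ne0,\text{ and all these positions have sign }b_y\text{ and modulus at least }2.\tag{18}$$
Choose $Y$ from Lemma 4 for this $j$ and $R_1$.

*Step 2: exchanging a finite segment.* By the Cauchy–Schwarz inequality, applied to averages of $\mathbf 1\{e_x\in P\}$ over $x\in2\mathbb Z^d$,
$$\limsup_{r\in2\mathbb Z^d,\ |r|\to\infty}\mathbb P(e_0,e_r\in P)\ge p_0^2.$$
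Using the orientation coin and (14), choose a large $r\in2\mathbb Z^d$ with three properties:

- $\mathbb P\{e_0,e_r\in P,\ t(r)\ge3\}\ge p_0^2/3$;
- outside an event of probability $\zeta$, all positions in (18), for all $y\in Y$, have modulus at most $|t(r)|-2$;
- none of $r$, $r+a$, $r-a$ belongs to $S\cup\{0\}$.

The exceptional events, taken over all $y\in Y$, have total probability at most $(2|Y|+1)\zeta\le p_0^2/12$.

Let $P_r$ be the part of $P$ strictly between $e_0$ and $e_r$. Let $\mathcal D$ be the event that $e_0,e_r\in P$, that $t(r)\ge3$, that no exceptional event occurs, and that $P_r\cup\{e_0,e_r\}\subset E(\Lambda)$. For a sufficiently large finite $\Lambda$, we have $\mathbb P(\mathcal D)\ge p_0^2/5$.

On $\mathcal D$, delete $e_0$ and $e_r$ from the matchings that contain them, and exchange the two matchings along $P_r$. Call the result $(\tilde M,\tilde M')$. Each of $\tilde M,\tilde M'$ is a matching that misses exactly one endpoint of $e_0$ and one endpoint of $e_r$.

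Only finitely many edges have changed, so $\nu_{\tilde M}=\nu_M$ and $\nu_{\tilde M'}=\nu_{M'}$. In the window at $y\in Y$, the new pair equals $(N,N')$ if $b_y=1$, and it equals $(M,M')$ if $b_y=-1$. By (17),
$$\hat b_y(\tilde M)=\hat b_y(\tilde M')=b_y\qquad\text{on }\mathcal D,\text{ for all }y\in Y.\tag{19}$$

*Step 3: domination by a product measure.* Define a measure on matchings by
$$\mathfrak m(B)=\int\sum_{\substack{u\in e_0\cap\Lambda(\xi)\\ v\in e_r\cap\Lambda(\xi)}}\ \sum_I\frac{w(I)}{Z(\Lambda(\xi))}\,\mathbf 1\{I\cup(\xi\setminus E(\Lambda))\in B\}\ \mu(d\xi),$$
where $I$ ranges over the perfect matchings of $\Lambda(\xi)\setminus\{u,v\}$. Each difference $v-u$ is $r$ or $r\pm a$. By Theorem 2, the total mass of $\mathfrak m$ is at most $4C_0$.

The map $(M,M')\mapsto(\tilde M,\tilde M')$ does not depend on the orientation and changes only edges in $E(\Lambda)$. It is injective, because $P_r$ is the only component of $\tilde M\triangle\tilde M'$ that is a finite path. It also satisfies
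$$w(M_\Lambda)\,w(M'_\Lambda)=w(a)^2\,w(\tilde M_\Lambda)\,w(\tilde M'_\Lambda).$$
Condition on the edges of both samples outside $E(\Lambda)$, and use the independence of $M$ and $M'$. For every measurable $B$ we obtain
$$\mathbb P(\mathcal D,\ \tilde M\in B,\ \tilde M'\in B)\le w(a)^2\,\mathfrak m(B)^2.\tag{20}$$

For $\beta\in\{-1,1\}^Y$, let $B_\beta=\{\eta:\hat b_y(\eta)=\beta_y\text{ for all }y\in Y\}$. These sets are disjoint. By Lemma 4, (19) and (20),
$$\mathbb P(\mathcal D,\ b_y=\beta_y\text{ for all }y\in Y)\le\min\{(2/3)^j,\ w(a)^2\mathfrak m(B_\beta)^2\}\le(2/3)^{j/2}\,w(a)\,\mathfrak m(B_\beta).$$
Summing over $\beta$ gives (16), a contradiction. Hence every invariant Gibbs measure is tail trivial.

*Step 4: uniqueness.* Suppose that a tail-trivial Gibbs measure $\mu$ is a mixture of Gibbs measures $\rho$. Almost every $\rho$ is concentrated on $\{\eta:\nu_\eta=\mu\}$, and so
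$$\rho=\int\nu_\eta\,\rho(d\eta)=\mu.\tag{21}$$
Applied to the average of two invariant Gibbs measures, this shows that they coincide. Applied to the average of the finitely many translates of a periodic Gibbs measure, it shows that this measure is $\mu_w$. ∎

*Proof of Corollary 3.* Part 1 holds because every limit point is an invariant Gibbs measure. Part 2 follows from tail triviality and backward martingale convergence in $L^1$.

For part 3, take any $\xi_L\in\Omega$ and let $x$ be uniform in $\Lambda_L$. Every limit in distribution of the random measure $\theta_x\gamma_{\Lambda_L}(\cdot\mid\xi_L)$ is almost surely Gibbs, and its mean is translation invariant. That mean is $\mu_w$, so the limit equals $\mu_w$ almost surely by (21).

For parts 4 and 5, note that specific entropy exists for every invariant measure. Formula (8) with Lemmas 2 and 3 then shows that the free energy exists. It also shows that the invariant measures maximizing specific entropy plus mean log-weight per site are exactly the Gibbs ones. This proves part 5.

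Finally, if $w_k\to w$, every limit point of $\mu_{w_k}$ is an invariant Gibbs measure for $w$, which proves continuity. The derivative of $n^{-1}\log Z(\mathbb T_L)$ in $\log w(a)$ is the torus probability of the edge $\{0,a\}$. By part 1, it converges boundedly to a continuous function of $w$. Integrating proves part 4. ∎
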